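\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qle}{\sim_{\Q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}
\title{Boundedness of pluricanonical maps via Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Hacon--M\textsuperscript{c}Kernan,
Takayama and Tsuji that the $r$th pluricanonical map of a variety of general
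type is birational once $r$ exceeds a bound depending only on the dimension.
A large pluricanonical system determines a fibration, and a Wronskian along
the fibres shows that a small multiple of the canonical divisor dominates a
very positive divisor from the base. The only deep results used are resolution
of singularities and Kawamata--Viehweg vanishing.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of general type, and let $k(X)$
be the least positive integer such that the pluricanonical map $\phi_{rK_X}$ is
birational for every $r\geq k(X)$. Riemann--Roch gives $k(X)\leq 3$ for curves,
and Bombieri \cite{Bombieri} showed that $k(X)\leq 5$ for surfaces. The
corresponding statement in every dimension is due to Hacon and
M\textsuperscript{c}Kernan \cite{HM}, Takayama \cite{Takayama} and Tsuji
\cite{Tsuji}:

\begin{theorem}\label{t_main}
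For every $n\geq 1$ there is an integer $r_n$ such that $\phi_{rK_X}$ is
birational whenever $r\geq r_n$ and $X$ is a smooth projective $n$-fold of
general type.
\end{theorem}

As in those papers, it has the following consequence:

\begin{corollary}\label{c_vol}
Every smooth projective $n$-fold of general type has $\vol(K_X)\geq r_n^{-n}$.
Those for which $\vol(K_X)$ is at most a given constant form a birationally
bounded family.
\end{corollary}

The three original proofs follow a plan of Tsuji. One creates a log canonical
centre through a very general point and cuts it down, using pluricanonical forms
on the centre. The difficulty is to compare these with forms on $X$. In
\cite{HM} this takes weak positivity for log pairs, an extension theorem based
on a new kind of multiplier ideal, a limiting argument and inversion of
adjunction. The shortest version known to us is sketched in \cite[\S 1.3]{HMX}.
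It works on the canonical model, and so rests on \cite{BCHM}, and it also quotes
Kawamata's subadjunction theorem, inversion of adjunction and the invariance of
plurigenera.

The proof given here quotes none of these results, and it involves neither log
canonical centres nor multiplier ideals. The inductive hypothesis is applied
once, to a fibre $F$ of a morphism, where adjunction is just $K_F=K_X|_F$.

Here is an outline. Put $k=k(X)$ and $V=H^0(X,pK_X)$, where $p=(n+1)k+1$. If
$\dim V$ is bounded then $X$ is birationally bounded, and so $k$ is bounded.
Suppose that $\dim V$ is large. The base locus of the sections vanishing to
order $j$ at a general point grows with $j$, but its dimension can jump at most
$n$ times. So some component $F$ persists from order $j$ to a far larger order.
These subvarieties $F$ are the fibres of a map $f\colon X\dashrightarrow Y$, and
$V$ has rank at most $j^n$ over $\C(Y)$. Expand the elements of $V$ in a basis
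over $\C(Y)$. The coefficients form a linear system on $Y$ with members of very
high multiplicity at a general point. By Cramer's rule they are also ratios of
Wronskians, whose poles are controlled by $K_X$, $K_Y$ and the rank. It follows
that $\epsilon kK_X$, with $\epsilon$ small, dominates the pullback of a
$\Q$-divisor on $Y$ of Seshadri constant greater than $n$. This is enough to
lift sections from $F$, and we obtain $k\leq k/2+C$, where $C$ depends only on
$n$.

Several ingredients are borrowed. The division into a bounded case and a case
with many sections is Tsuji's, and induction through the fibres of a
pluricanonical pencil goes back to Koll\'ar \cite[4.6]{Kollar}. The lifting
lemma \eqref{l_siu}, which we prove in full, is the induction of Siu \cite{Siu}
and Kawamata \cite{Kawamata}, with an integral twist as in
\cite[4.1]{Takayama}. The fibration of \eqref{l_fibration} comes from the
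differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}, as
developed in \cite{HK} and \cite{Nakamaye}; it is a variant of a construction of
Lacini \cite[\S 3]{Lacini}. Such fibrations are used in \cite{Lacini},
\cite{CL} and \cite{Wang} to prove finer results on varieties of large volume,
taking \eqref{t_main} as known. The Wronskians are those of Roth's lemma
\cite{Roth}. Poles of determinants of sections over the function field of a base
are also estimated in \cite{HLS}, for another purpose and by means of a theorem
of Campana and P\u{a}un. What appears to be new is \eqref{t_base}, which moves
the positivity to the base by an elementary computation, and its use in place of
subadjunction.

All our constants are explicit, except for the one coming from the bounded case.
Thus \eqref{p_effective} reduces the problem of finding a value of $r_n$, raised
in \cite{HM}, to:

\begin{problem}
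Bound $k(X)$ explicitly, in terms of $n$ and $h$, when $X$ is of general type
and birational to a hypersurface of degree $h$ in $\PP^{n+1}$.
\end{problem}

\section{Preliminaries}

\subsection{Notation and conventions}

The ground field is $\C$. Divisors are integral, unless they are called
$\Q$-divisors. We write $D\preceq D'$ if $D'-D$ is linearly equivalent to an
effective divisor, and we call $D$ \textbf{free} if $|D|$ has no base points. A
\textbf{higher model} of $X$ is a smooth projective variety with a birational
morphism to $X$. Passing to a higher model, and pulling back a divisor $L$,
changes neither $H^0(mK_X+L)$, for $m\geq 0$, nor $k(X)$. A \textbf{fibration}
is a surjective morphism $f\colon X\to Y$ of smooth projective varieties, with
$\dim Y\geq 1$ and irreducible general fibre. The fibre may be a point. We
regard a point as a variety of general type, all of whose pluricanonical maps
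are birational.

We use Kawamata--Viehweg vanishing in the following form, see \cite[2.64]{KM}.
Let $D$ be a divisor on a smooth projective variety $X$ with $D\qle K_X+P+B$,
where $P$ is a nef and big $\Q$-divisor, and $B$ has simple normal crossings
support and coefficients in $[0,1)$. Then $H^1(X,D)=0$.

\subsection{Jets}

\begin{definition}
Let $L$ be a divisor on a smooth projective variety $X$. We say that $L$
\textbf{separates $s$-jets} if $H^0(X,L)\to\OO_X(L)\otimes\OO_X/\mm_x^{s+1}$ is
surjective for some point $x$. If $f\colon X\to Y$ is a fibration, then $L$
\textbf{separates $s$-jets along $f$} if
$H^0(X,L)\to\OO_X(L)\otimes\OO_F/\mm_x^{s+1}$ is surjective for some point $x$
at which $f$ is smooth, where $F$ is the fibre through $x$.

For an integer $t\geq 1$, we say that $L$ is \textbf{$t$-isolating} if a general
point $x$ is an isolated common zero of the sections of $L$ which vanish to
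order at least $t$ at $x$.
\end{definition}

The first two conditions say that a map of vector bundles is surjective at $x$,
so they hold at a general point if they hold at one. Hence all three are
preserved on adding an effective divisor, passing to a higher model, or taking
the moving part.

\begin{lemma}\label{l_jets}
Let $L$ and $L'$ be divisors on $X$.
\begin{enumerate}
\item If $L$ separates $s$-jets and $L'$ separates $s'$-jets, then $L+L'$
separates $(s+s')$-jets.
\item If $L$ separates $t$-jets and $t\geq 1$, then $L$ is $t$-isolating.
\item If $L$ separates $s$-jets along $f\colon X\to Y$, and $H$ separates
$s$-jets on $Y$, then $L+f^*H$ separates $s$-jets.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), multiply sections whose leading terms are prescribed monomials. The
rest is Nakayama's lemma. In (2) the sections vanishing to order $t$ generate
$\mm_x^t$, and in (3) the sections of $L$ generate $\OO_X/\mm_x^{s+1}$ as a
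module over $\OO_Y/\mm_{f(x)}^{s+1}$.
\end{proof}

\subsection{Adjoint linear systems}

The next two lemmas are standard; for the first, compare \cite{Demailly} and
\cite{EKL}. In both, $X$ is smooth and projective of dimension $n\geq 1$.

\begin{lemma}\label{l_adjoint}
Let $N$ and $L$ be divisors on $X$, and let $m\geq 1$ and $s\geq 0$ be integers.
\begin{enumerate}
\item If $N$ is free and $t$-isolating, and $\beta$ is the blow up of a general
point $x$, with exceptional divisor $E_x$, then $\beta^*N-tE_x$ is nef.
\item If $mL$ is $t$-isolating and $t>m(n+s)$, then $K_X+L$ separates $s$-jets.
\item If $mL$ is $t$-isolating and $t>2mn$, then $\phi_{K_X+L}$ is birational.
\end{enumerate}
\end{lemma}
\begin{proof}
If $C$ is a curve through $x$, then some member of $|N|$ has multiplicity at
least $t$ at $x$ and does not contain $C$. Thus $N\cdot C\geq t\mult_xC$. Since
$N$ is nef and $-E_x$ is $\beta$-ample, (1) follows. In particular
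$N^n\geq t^n$, so that $N$ is big.

For (2) and (3), pass to a higher model on which $|mL|=|N|+Z$, where $N$ is free
and $Z$ has simple normal crossings support. We may replace $L$ by
$L-\lfloor Z/m\rfloor\qle N/m+\{Z/m\}$. Fix a dense open set, disjoint from $Z$,
on which (1) holds. For $x$ in this set, the $\Q$-divisor
$\beta^*N/m-(n+s)E_x$ is nef and big in case (2). Vanishing on the blow up gives
$H^1(\OO_X(K_X+L)\otimes\mm_x^{s+1})=0$. In case (3), blow up any two distinct
points $x$, $x'$ of this set. Then $\beta^*N-\frac t2(E_x+E_{x'})$ is nef, being
the average of two nef divisors, and so $\beta^*N/m-n(E_x+E_{x'})$ is nef and
big. Thus $H^1(\OO_X(K_X+L)\otimes\mm_x\mm_{x'})=0$, and $K_X+L$ separates $x$
from $x'$.
\end{proof}

\begin{lemma}\label{l_degree}
If $\phi_L$ is birational, then $X$ is birational to a hypersurface in
$\PP^{n+1}$ of degree at most $h^0(K_X+(n+1)L)$.
\end{lemma}
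\begin{proof}
We may assume that $L$ is free. Let $X_i$ be the intersection of $i$ general
members of $|L|$. For $0\leq i<n$, vanishing shows that
\[
H^0(X_i,K_{X_i}+(n+1-i)L)\longrightarrow H^0(X_{i+1},K_{X_{i+1}}+(n-i)L)
\]
is surjective. As $X_n$ consists of $L^n$ points, the degree $L^n$ of
$\phi_L(X)$ is at most $h^0(K_X+(n+1)L)$. Now take a general projection.
\end{proof}

\section{Lifting sections from a fibre}

The aim of this section is to prove:

\begin{theorem}\label{t_lift}
Let $f\colon X\to Y$ be a fibration and put $c=\dim Y$. Suppose that $f$ is
smooth along $F=f^{-1}(y)$ and that $\phi_{rK_F}$ is birational. Let $L$ be a
divisor with $L\qle K_X+f^*H+G$, where
\begin{enumerate}
\item $G$ is an effective $\Q$-divisor whose support does not contain $F$, and
\item $H$ is a nef $\Q$-divisor, and $\beta^*H-(c+\delta)E_y$ is nef on the blow
up $\beta\colon Y_1\to Y$ of $y$, for some $\delta>0$.
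\end{enumerate}
Then there is a divisor $A$ on $X$ such that $mrL+A$ separates $m$-jets along
$f$ for all sufficiently divisible $m$.
\end{theorem}

We first treat extension from a divisor. Let $W$ be smooth, and let $E+G$ have
simple normal crossings support, where $E$ is prime, $E$ is not a component of
$G$, and the coefficients of $G$ lie in $[0,1)$. If $\tau\colon W'\to W$ is a
higher model and $E'$ is the strict transform of $E$, then the usual discrepancy
computation \cite[2.31]{KM} gives
\begin{equation}\label{e_plt}
\tau^*(K_W+E+G)=K_{W'}+E'+G',\qquad\text{where}\quad\lfloor G'\rfloor\leq 0.
\tag{$*$}
\end{equation}

\begin{lemma}\label{l_siu}
Let $W$, $E$ and $G$ be as above, with $W$ projective. Let $L$ be a divisor with
$L\qle K_W+E+G+Q$, where $Q$ is a nef $\Q$-divisor and $Q-\delta E$ is
pseudo-effective for some $\delta>0$. Suppose that $qL|_E\sim M+\Gamma$, where
$q\geq 1$, $M$ is free and $\Gamma$ is effective.

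Then there is a very ample divisor $A$ such that, for all $i\geq 0$, every
section of $(iqL+A)|_E$ which vanishes on $i\Gamma$ extends to $W$.
\end{lemma}
\begin{proof}
Choose $A$ very ample, with $H^1(W,A-E)=0$ and with $(iL+A)|_E$ very ample for
$0\leq i<q$. Put $L_i=iL+A$ and $\Gamma_i=\lfloor i/q\rfloor\Gamma$. Then
$A_i=L_i|_E-\Gamma_i$ is very ample for every $i\geq 0$. We show by induction on
$i$ that every section of $L_i|_E$ which vanishes on $\Gamma_i$ extends. For
$i=0$ this holds by the choice of $A$.

Assume it for $i$. Let $\tau\colon W'\to W$ be a log resolution of $E+G$ and of
$|L_i|$, and write $\tau^*|L_i|=|N|+Z$, with $N$ free. As $A_i$ is free, the
inductive hypothesis shows that $Z$ does not contain $E'$, and that
$Z|_{E'}\leq\tau^*\Gamma_i$. In particular $N|_{E'}\succeq\tau^*A_i$ is big. The
nef $\Q$-divisor $N+\tau^*Q$ is therefore big, since with $n=\dim W$ we have
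\[
(N+\tau^*Q)^n\geq N^{n-1}\cdot\tau^*Q\geq\delta N^{n-1}\cdot E'>0.
\]
By \eqref{e_plt}, $C=-\lfloor G'\rfloor$ is effective and exceptional, and
\[
\tau^*L_{i+1}-Z+C\qle K_{W'}+E'+\{G'\}+(N+\tau^*Q).
\]
By vanishing, every section of the left hand side extends from $E'$ to $W'$.

Now let $s$ be a section of $L_{i+1}|_E$ which vanishes on
$\Gamma_{i+1}\geq\Gamma_i$. Then $\tau^*s$ vanishes on $Z|_{E'}$. So its product
with the equation of $C$ extends to a section of $\tau^*L_{i+1}+C$. As $C$ is
exceptional, this comes from a section of $L_{i+1}$, which restricts to $s$.
\end{proof}

\begin{proof}[Proof of \eqref{t_lift}]
Let $\pi\colon X_1=X\times_YY_1\to X$ be the blow up of $F$. The projection
$f_1\colon X_1\to Y_1$ is smooth along the exceptional divisor
$E_1=F\times\PP^{c-1}$, and $K_{X_1}+E_1=\pi^*K_X+cE_1$. Let
$\rho\colon W\to X_1$ be a log resolution of $E_1+\pi^*G$, let $E$ be the strict
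transform of $E_1$, and let $\mu\colon W\to X$ and $g\colon E\to F$ be the
induced maps. We may assume that $g^*|rK_F|=|M|+B$, with $M$ free. Define $G_W$,
$L'$ and $Q$ by
\begin{gather*}
K_W+E+G_W=\rho^*(K_{X_1}+E_1+\pi^*G),\\
L'=\mu^*L-\lfloor G_W\rfloor,\qquad Q=\rho^*f_1^*(\beta^*H-cE_y).
\end{gather*}
Then $L'\qle K_W+E+\{G_W\}+Q$. By (1), $E$ is not a component of $G_W$ or of
$\mu^*G$. By (2), $Q$ is nef and $Q-\delta E$ is pseudo-effective. Applying
\eqref{e_plt} to $(X_1,E_1)$ gives $G_W\leq\mu^*G$, and
\[
L'|_E\qle g^*K_F+(\mu^*G-\lfloor G_W\rfloor)|_E.
\]
Hence $qrL'|_E\sim qM+\Gamma$ for some $q\geq 1$ and some effective divisor
$\Gamma$. By \eqref{l_siu}, there is a very ample divisor $A'$ such that the
restriction of $|mrL'+A'|$ to $E$ contains $|mM+A'|_E|+(m/q)\Gamma$, whenever
$q$ divides $m$.

Near a general point of $E$ the map $f_1\circ\rho$ is smooth, $g$ identifies its
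fibre with $F$, and $|M|$ embeds this fibre. So $mrL'+A'$ separates $m$-jets
along $f_1\circ\rho$ at that point, and hence at a general point of $W$. As
$\mu_*L'\leq L$, we may take $A=\mu_*A'$.
\end{proof}

\section{Descending positivity to the base}

This section contains the main step:

\begin{theorem}\label{t_base}
Given positive integers $n$ and $\lambda$, there is an integer $h(n,\lambda)$
with the following property.

Let $X$ be a smooth projective $n$-fold and let $p$ be a positive integer.
Suppose that $\phi_{pK_X}$ is birational and that $h^0(pK_X)>h(n,\lambda)$.
Then, after replacing $X$ by a higher model, there are a fibration
$f\colon X\to Y$, a free divisor $H$ on $Y$ and positive integers $l$ and $t$
such that
\[
f^*H\preceq lK_X,\qquad H\text{ separates $t$-jets},\qquad
\frac lt\leq\frac p\lambda.
\]
\end{theorem}

We need two lemmas. The first supplies the fibration.

\begin{lemma}\label{l_fibration}
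Fix $n\geq 1$ and integers $T(j)\geq j$, for $j\geq 1$. Put $j_0=1$ and
$j_{i+1}=j_i+T(j_i)$. Let $X$ be a smooth projective $n$-fold, and let
$V\subset\C(X)$ be a finite dimensional vector space with $\dim V>j_n^n$.

Then, after replacing $X$ by a higher model, there are an integer $j\geq 1$ and
a fibration $f\colon X\to Y$ whose general fibre $F$ satisfies:
\begin{enumerate}
\item $\dim V|_F\leq j^n$, and
\item near a general point of $F$, the elements of $V$ which vanish to order at
least $T(j)$ along $F$ have common zero set $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U\subset X$ be a dense affine open set, with \'etale coordinates, on which
the elements of $V$ are regular. For $x\in U$ let $V_j(x)=V\cap\mm_x^j$. Its
codimension in $V$ is at most $j^n$. Shrinking $U$, we may assume that this
codimension is independent of $x$, for every $j\leq j_n$. Then the $V_j(x)$ form
a subbundle of $U\times V$, which is generated by its module of sections
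$\VV_j$. We view $\VV_j$ as the set of functions $\sigma(x,z)$ in
$\OO(U)\otimes V\subset\OO(U\times U)$ which vanish to order at least $j$ along
the diagonal $\Delta$. Differentiation with respect to a coordinate of $x$ sends
$\VV_{j+1}$ into $\VV_j$.

Let $B_j\subset U\times U$ be the common zero set of $\VV_j$. Its fibre over $x$
is the common zero set of $V_j(x)$. We have
$\Delta\subset B_1\subset B_2\subset\cdots$, and $B_{j_n}\neq U\times U$ because
$\dim V>j_n^n$. Choose irreducible components $Z_i$ of $B_{j_i}$ with
$\Delta\subset Z_0\subset\dots\subset Z_n$. Their dimensions lie between $n$ and
$2n-1$, so two consecutive ones coincide. We obtain $j$, and an irreducible
variety $Z\supset\Delta$ which is a component of both $B_j$ and $B_{j+T}$, where
$T=T(j)$. Write $\dim Z=n+d$, so that $d<n$. Both projections $Z\to U$ are
surjective.

\begin{claim}\label{c_diff}
If $(x,z)\in Z$, then $V_{j+T}(x)\subset V_T(z)$.
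\end{claim}
\begin{proof}[Proof of Claim]
Let $\sigma\in\VV_{j+T}$. Its derivatives in $x$ of order at most $T$ lie in
$\VV_j$, and so vanish on $Z$. At a general point of $Z$ the second projection
$Z\to U$ is smooth, so the $x$-directions span the normal space of $Z$. Hence
$\sigma$ has multiplicity at least $T$ at a general point of $Z$, and so at
every point of $Z$. Now restrict $\sigma$ to $\{x\}\times U$.
\end{proof}

Put $F_x=\{\,z\in U \mid (x,z)\in Z\,\}$. For general $x$, every component of
$F_x$ has dimension $d$ and contains $x$. Indeed the components of the geometric
generic fibre of the first projection are Galois conjugate, and $\Delta$ gives a
rational point, which therefore lies on all of them.

Let $(x,z)$ be a general point of $Z$. Then each of $x$ and $z$ is a general
point of $U$. As $Z$ is a component of $B_{j+T}$, the zero set of $V_{j+T}(x)$
coincides with $F_x$ near $z$, and it is smooth of dimension $d$ there. This
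zero set contains $F_z$, since $V_j(z)$ vanishes on $F_z$ and
$V_{j+T}(x)\subset V_j(z)$ by \eqref{c_diff}. So every component of $F_z$ is
equal to the unique component of $F_x$ through $z$. It follows that $F_z$ is
irreducible for general $z$, and then that $F_z=F_x$ for general $(x,z)\in Z$.

Consider the rational map from $X$ to its Chow variety which sends $x$ to the
closure of $F_x$. Its fibre through a general point $x$ contains a dense open
subset of $F_x$, as we have just seen. It is contained in the closure of $F_x$,
since $z\in F_z$ for every $z$. Resolving the image and the map, we obtain a
fibration whose general fibre is birational to $F_x$. Now (1) holds because
$V_j(x)$ vanishes on $F_x$. By \eqref{c_diff}, $V_{j+T}(x)$ vanishes to order at
least $T$ along $F_x$, and $F_x$ is a component of its zero set. This gives (2).
\end{proof}

The second lemma is the classical Wronskian criterion.

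\begin{lemma}\label{l_wronskian}
Let $f\colon X\to Y$ be a fibration, let $z_1,\dots,z_d$ be a transcendence
basis of $\C(X)$ over $\C(Y)$, and let $\partial_i=\partial/\partial z_i$ be the
corresponding $\C(Y)$-linear derivations of $\C(X)$. If
$u_1,\dots,u_e\in\C(X)$ are linearly independent over $\C(Y)$, then there are
multi-indices $\alpha_1,\dots,\alpha_e$ with $|\alpha_i|<e$ and
$\det(\partial^{\alpha_i}u_k)\neq 0$.
\end{lemma}
\begin{proof}
Let $S_i\subset\C(X)^e$ be the $\C(X)$-span of the vectors
$\partial^\alpha(u_1,\dots,u_e)$ with $|\alpha|\leq i$. These spaces increase
strictly until they are preserved by $\partial_1,\dots,\partial_d$, and are
constant from then on. So $S_{e-1}$ is preserved. The derivatives of its reduced
echelon basis lie in $S_{e-1}$ and vanish in every pivot position, so they are
zero. The entries of this basis are thus algebraic over $\C(Y)$, and they lie in
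$\C(Y)$ because the general fibre is irreducible. If $S_{e-1}$ were a proper
subspace, it would therefore satisfy a nontrivial linear equation over $\C(Y)$,
contrary to the independence of the $u_k$.
\end{proof}

\begin{proof}[Proof of \eqref{t_base}]
Take $T(j)=8n\lambda j^{2n}$ in \eqref{l_fibration}, and let
$h(n,\lambda)=j_n^n$. Fix a nonzero $p$-canonical form. On any higher model let
$D\sim pK_X$ denote its divisor, so that $V=H^0(X,D)\subset\C(X)$ is independent
of the model. Let $j$ and $f\colon X\to Y$ be given by \eqref{l_fibration}, and
put
\[
c=\dim Y,\qquad d=n-c,\qquad b=2j^{2n},\qquad T=T(j)=4n\lambda b.
\]

Let $u_1,\dots,u_e\in V$ be a basis of the $\C(Y)$-span of $V$, and write
\[
v=\sum_{i=1}^e a_i(v)u_i\qquad\text{for $v\in V$, where $a_i(v)\in\C(Y)$.}
\]
Let $P\subset\C(Y)$ be the $\C$-span of all the $a_i(v)$. It is finite
dimensional and contains $1$. Passing to higher models of $Y$ and $X$, we may
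assume that $P$ generates an invertible sheaf $\OO_Y(H_0)\subset\C(Y)$.

As $\phi_{pK_X}$ is birational, $V$ contains a transcendence basis
$z_1,\dots,z_d$ of $\C(X)$ over $\C(Y)$. Choose $\alpha_1,\dots,\alpha_e$ by
\eqref{l_wronskian}, and put
\[
\Wr(v_1,\dots,v_e)=\det(\partial^{\alpha_i}v_k),\qquad
w=\Wr(u_1,\dots,u_e)\neq 0.
\]
The $\partial_i$ are tangent to a general fibre $F=f^{-1}(y)$, and
$w|_F\neq 0$. So the $u_i|_F$ are linearly independent over $\C$, and
$e\leq j^n$ by (1) of \eqref{l_fibration}.

\begin{claim}\label{c_isolating}
$H_0$ is $T$-isolating.
\end{claim}
\begin{proof}[Proof of Claim]
As $y$ is general, all the elements of $P$ are regular at $y$. Suppose that
$0\neq v\in V$ vanishes to order at least $T$ along $F$. Let $\nu$ be the least
order of the $a_i(v)$ at $y$, and let $\bar a_i$ be their terms of degree $\nu$.
The term of degree $\nu$ of $v$ along $F$ is $\sum\bar a_i\,u_i|_F$, which is
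nonzero by linear independence. So $\nu\geq T$. If all these $a_i(v)$, for all
such $v$, vanished on a curve through $y$, then all such $v$ would vanish on its
inverse image. As $f$ is smooth along $F$, this contradicts (2) of
\eqref{l_fibration}.
\end{proof}

\begin{claim}\label{c_poles}
$f^*(H_0+bK_Y)\preceq lK_X$, where $l=b(1+(2d+1)p)$.
\end{claim}
\begin{proof}[Proof of Claim]
Near any point of $X$, let $s$ be an equation of $D$, and let $y_1,\dots,y_c$ be
local coordinates on $Y$. The $1$-forms
\[
f^*dy_1,\ \dots,\ f^*dy_c,\ s^2dz_1,\ \dots,\ s^2dz_d
\]
are regular, since each $sz_i$ is regular, and they are generically independent.
Their wedge product is independent of the choices up to a unit, and it defines
an effective divisor
\[
R\sim K_X-f^*K_Y+2dD.
\]
By Cramer's rule, the vector fields of the dual frame have poles at most $R$.
Since $\partial_i$ is $s^2$ times one of them, it too has poles at most $R$.

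Put $S=D+R$. If a function has poles at most $mS$, then by the quotient rule its
image under $\partial_i$ has poles at most $(m+2)S$. So if $v\in V$ and
$|\alpha|<e$, then $\partial^\alpha v$ has poles at most $2eS$. Hence the
Wronskian of any $e$ elements of $V$ has poles at most $2e^2S\leq bS$. But $\Wr$
is alternating and $\C(Y)$-multilinear, so that
\[
w\cdot a_i(v)=\Wr(u_1,\dots,u_{i-1},v,u_{i+1},\dots,u_e).
\]
Thus $wP\subset H^0(X,bS)$. As $P$ generates $\OO_X(f^*H_0)$, multiplication by
$w$ embeds this sheaf in $\OO_X(bS)$. Finally, $bS\sim lK_X-bf^*K_Y$.
\end{proof}

By (2) of \eqref{l_adjoint}, if a divisor on $Y$ is $T'$-isolating and
$T'>c+1$, then its sum with $K_Y$ separates $(T'-c-1)$-jets, and so is
$(T'-c-1)$-isolating. Starting from \eqref{c_isolating}, we apply this $b$
times. Since $T-b(c+1)\geq 2n\lambda b$, we find that $H_0+bK_Y$ separates
$t$-jets, where $t=2n\lambda b$. Pass to higher models on which the moving part
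$H$ of the pullback of this divisor is free. Then $H$ separates $t$-jets, and
$f^*H\preceq lK_X$ by \eqref{c_poles}. As $d<n$, we have $l\leq 2nbp$, that is,
$l/t\leq p/\lambda$.
\end{proof}

\section{Effective birationality}

We now combine \eqref{t_lift} and \eqref{t_base} to bound $k(X)$ outside a
bounded family.

\begin{proposition}\label{p_effective}
Let $r$ be a positive integer such that $\phi_{rK_F}$ is birational for every
smooth projective variety $F$ of general type and dimension less than $n$. Put
$\lambda=4n^2(n+2)(r+1)$.

If $X$ is a smooth projective $n$-fold of general type, then either
\[
k(X)\leq 8n(r+1)+4,
\]
or $X$ is birational to a hypersurface in $\PP^{n+1}$ of degree at most
$h(n,\lambda)$.
\end{proposition}
\begin{proof}
Put $k=k(X)$ and $p=(n+1)k+1$. If $h^0(pK_X)\leq h(n,\lambda)$, apply
\eqref{l_degree} to $kK_X$. Otherwise let $f$, $H$, $l$ and $t$ be given by
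\eqref{t_base}, and put
\[
a=\lfloor nl/t\rfloor+1\qquad\text{and}\qquad H'=\frac alH.
\]
Then $aK_X\qle f^*H'+G$ with $G\geq 0$, and $at/l>n\geq\dim Y$. Let $y\in Y$ be
general. By (1) of \eqref{l_adjoint}, $\beta^*H'-(at/l)E_y$ is nef. The fibre
$F$ over $y$ is not contained in the support of $G$, and $K_F=K_X|_F$ is big, so
that $\phi_{rK_F}$ is birational. Thus \eqref{t_lift} applies to $L=(a+1)K_X$
and gives a divisor $A$. For $m$ sufficiently large and divisible,
\begin{enumerate}
\item $mr(a+1)K_X+A$ separates $m$-jets along $f$,
\item $mH'$ separates $m$-jets on $Y$, and $f^*(mH')\preceq maK_X$, and
\item $A\preceq mK_X$, as $K_X$ is big.
\end{enumerate}
By \eqref{l_jets}, $msK_X$ separates $m$-jets, where $s=(r+1)(a+1)$. Hence
$ms(iK_X)$ is $mi$-isolating for every $i\geq 1$. By (3) of \eqref{l_adjoint},
$\phi_{(i+1)K_X}$ is birational for every $i>2ns$. Since
$a\leq np/\lambda+1$ and $p\leq(n+2)k$, we conclude that
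\[
k\leq 2ns+2\leq 2n(r+1)\left(\frac{n(n+2)k}{\lambda}+2\right)+2
=\frac k2+4n(r+1)+2.\qedhere
\]
\end{proof}

\section{Proof of \eqref{t_main}}

It remains to treat the bounded case. Here one usually quotes the invariance of
plurigenera, but \eqref{t_lift} suffices.

\begin{lemma}\label{l_bounded}
Fix $n$ and $h$. Then $k(X)$ is bounded as $X$ ranges over the smooth projective
varieties of general type which are birational to a hypersurface of degree $h$
in $\PP^{n+1}$.
\end{lemma}
\begin{proof}
Let $S$ be an irreducible closed subset of the projective space of hypersurfaces
of degree $h$. By Noetherian induction, it is enough to find a bound over some
dense open subset of $S$. We may assume that $\dim S\geq 1$ and that the general
member is reduced and irreducible. Resolving $S$ and the universal hypersurface,
we obtain a fibration $f\colon\mathcal X\to Y$, and a common dense open subset
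of $Y$ and $S$ over which $f$ is smooth, with fibres birational to the
corresponding hypersurfaces.

If none of these fibres is of general type there is nothing to prove. Otherwise
let $F$ be one which is, and choose $r$ with $\phi_{rK_F}$ birational. Apply
\eqref{t_lift} to $L=K_{\mathcal X}+f^*H$, where $H$ is $\dim Y+1$ times a very
ample divisor and $G=0$. On the geometric generic fibre $F_\eta$ we get
\[
h^0(F_\eta,mrK_{F_\eta}+A|_{F_\eta})\geq\binom{m+n}{n}
\]
for all sufficiently divisible $m$. Removing the fixed divisor $A$ changes the
left hand side by $O(m^{n-1})$, so $K_{F_\eta}$ is big. Choose $e$ such that the
$e$th and $(e+1)$st pluricanonical maps of $F_\eta$ are birational. The same
then holds for the fibres over a dense open subset of $Y$. These fibres have
$k\leq e^2$, since every integer which is at least $e^2$ is a sum of copies of
$e$ and $e+1$.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}]
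Put $r_0=1$ and suppose that $r_0,\dots,r_{n-1}$ have been found. Apply
\eqref{p_effective}, with $r$ equal to their maximum. In the first alternative
$k(X)$ is bounded explicitly, and in the second it is bounded by
\eqref{l_bounded}.
\end{proof}

\begin{proof}[Proof of \eqref{c_vol}]
By \eqref{t_main}, $X$ is birational to its image under $\phi_{r_nK_X}$. The
degree of this image is at least $1$ and at most $r_n^n\vol(K_X)$. This gives
the first statement, and a general projection to $\PP^{n+1}$ gives the second.
\end{proof}

\end{document}
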